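\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Tmix}{T_{\rm mix}}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Optimal mixing time bounds for shuffles with collisions,\\
the Thorp shuffle and the $L$-reversal chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that a shuffle built from collisions mixes a deck of $n$ cards in
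$O((\tau+1/\kappa)\log n)$ steps. Here $\tau$ is the relaxation time of a pair
of cards, and $\kappa$ is the least probability that a given card collides in
one step. Neither term can be improved. We also remove a factor $\log n$ from
the bound that follows from Morris's condition on pairs of cards.

For the Thorp shuffle we prove that the mixing time is $\Theta(\log n)$ for all
even $n$. This was known only for powers of $2$; for other $n$ the best bound
was $O(\log^4 n)$.

For the $L$-reversal chain we prove Durrett's conjecture that the mixing time is
$O(\max(n,n^3/L^3)\log n)$. The main theorem also gives Oliveira's conjectured
bound for the interchange process on an arbitrary weighted graph.
\end{abstract}

\section{Introduction}

A deck cannot be close to random before each pair of its cards is. For many
shuffles not much more time than this is needed, and Morris \cite{M09} turned
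this observation into a method. He studied \emph{Monte shuffles}, which are
built from \emph{collisions}: two cards are brought together, and a fair coin
decides whether they are exchanged. His main theorem assumes that in a run of
$t$ steps card $i$ is matched with each card $j\le i$ with probability at least
$\alpha_i/i$ (see Section~\ref{warm}), and it bounds the relative entropy lost
during the run. If every $\alpha_i$ is at least $\alpha$, a fraction
$c\alpha/\log n$ of the entropy is lost, so the deck is mixed after
$O(t\alpha^{-1}\log^2 n)$ steps.

In this paper we lower this to the optimal $O(t\alpha^{-1}\log n)$, and then we
dispense with the matching hypothesis. Our main result,
Theorem~\ref{main}, says that every Monte shuffle mixes in
\begin{equation}\label{intro}
O\bigl((\tau+1/\kappa)\log n\bigr)
\end{equation}
steps, where $\tau$ is the relaxation time of the Markov chain performed by two
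cards and $\kappa$ is the least probability that a given card collides in one
step. No reversibility or regularity is assumed. The time $\tau$ is at most
three times the mixing time of two cards. Examples show that both terms in
\eqref{intro} are needed, and that two cards cannot be replaced by one.

The proof follows the conditional law of one card given the paths of some of the
others. This device goes back to Morris \cite{M06,M08} and was used in $\ell^2$
form by Hoang, Morris and Rogaway \cite{HMR}. It shows that a large fraction of
the deck is mixed. To pass to the whole deck we use a recent argument of OpenAI
\cite{OA1,OA2}, reproduced as Lemma~\ref{blocks}. The main new work is in
Section~\ref{secmain}, where we prove that for an arbitrary Monte shuffle the
conditional law flattens at a rate determined by two cards.

\subsection{Applications}

Let $\pi_{(t)}$ be the permutation of the deck after $t$ shuffles. The mixing
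time $\Tmix$ is the least $t$ for which the law of $\pi_{(t)}$ is within $1/4$ of
uniform in total variation. We shall bound the larger quantity
\[
T_*=\min\Bigl\{t:\ \P(\pi_{(t)}=\sigma)\ge\frac{1-1/n}{n!}\ \text{ for all }\sigma\in S_n\Bigr\}.
\]
For $t\ge T_*$ the law of $\pi_{(t)}$ is a mixture that gives weight $1-1/n$ to
the uniform distribution. By convexity, $T_*$ shuffles therefore divide the
relative entropy of any initial distribution by at least $n$.

We begin with the shuffle of Thorp \cite{Th}. An even deck is cut exactly in
half and the halves are interleaved, with a fair coin deciding, for each $k$,
which of the two $k$th cards falls first. For $n$ a power of $2$, the bound
$O(\log^{44}n)$ of Morris \cite{M08} was improved in \cite{MT,M09,M13,J}, and
the optimal order $\log n$ was reached in \cite{OA1}. That proof uses the
coordinates of the hypercube and leaves other deck sizes open. For those, the
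best bound we know of is $O(\log^4n)$, from \cite{M09}. We prove that
$\Tmix=\Theta(\log n)$ for all even $n$ (Theorem~\ref{thorp}). Here
\eqref{intro} is not enough by itself, and we adapt the recursion of \cite{OA1}.

Next we treat the $L$-reversal chain, in which $n$ cards lie on a cycle and each
step reverses a random arc of length at most $L$. Durrett \cite{D} conjectured
that its mixing time has order $(n\vee n^3/L^3)\log n$, and he proved the lower
bound. Cancrini, Caputo and Martinelli \cite{CCM} showed that the relaxation
time has order $n\vee n^3/L^3$, and Morris \cite{M09} proved the upper bound
with $\log^3n$ in place of $\log n$. We prove the conjecture for all $L$
(Theorem~\ref{lrev}).

Finally, consider the interchange process on a weighted graph whose random walk
has spectral gap $\lambda$. Oliveira \cite{O} conjectured that it mixes no more
slowly, up to a constant, than $n$ independent walks, that is, in time
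$O(\lambda^{-1}\log n)$; see \cite[Conjecture 1]{HS}. For earlier progress see
\cite{AK,HP,HS} and the recent paper of Alon \cite{A}. We prove this bound for
all weighted graphs (Theorem~\ref{inter}).

Section~\ref{secback} collects the tools we need. In Section~\ref{secgen} we
define Monte shuffles, reduce mixing to an estimate for one card, and prove the
improved bound under Morris's hypothesis. Section~\ref{secmain} contains the
main theorem, and the last three sections contain the applications. Throughout,
$n$ is larger than a universal constant, and all implied constants are
universal. We do not address cutoff.

\section{Background}\label{secback}

Write $[n]=\{1,\dots,n\}$. Card $x$ is the card that starts in position $x$, and
$\sigma(x)$ is its position under $\sigma\in S_n$. Products of permutations are
read from right to left. The matrix $U_\sigma$ is defined by
$U_\sigma\delta_x=\delta_{\sigma(x)}$. We use $|\cdot|$ for the Euclidean norm
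of a vector and the Hilbert--Schmidt norm of a matrix. A \emph{$p$-random set}
contains each element of $[n]$ independently with probability $p$.

The first lemma is a form of the eight-block argument of \cite{OA1,OA2}. We
include the proof because we need a pointwise conclusion for every $n$. It uses
a theorem of Liebeck and Shalev \cite[Theorem 2.6]{LS}: for fixed $s>0$,
\begin{equation}\label{zeta}
\sum_\rho(\dim\rho)^{-s}=2+O(n^{-s}),
\end{equation}
where $\rho$ runs over the irreducible representations of $S_n$.

\begin{lemma}\label{blocks}
Let $\sigma$ be a random permutation. For $F\subset[n]$, let $d(F)$ be the total
variation distance between the law of $(\sigma(x))_{x\notin F}$ and the
corresponding law for a uniform permutation. Suppose that $[n]$ is partitioned
into sets $F^1,\dots,F^8$ with $\sum_id(F^i)\le n^{-2}$, and that
$|\E\sgn\sigma|\le n^{-2}$. Then a product of ten independent copies of $\sigma$
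takes every value with probability at least $(1-1/n)/n!$.
\end{lemma}

\begin{proof}
Let $\mu$ be the law of $\sigma$, and let $H_i$ be the group of permutations of
$F^i$. Then $d(F^i)$ is the distance of the coset $\sigma H_i$ from uniform. The
cosets of $H_i$ to which $\mu$ gives more than twice their uniform measure have
total mass at most $2d(F^i)$. Delete these cosets, for all $i$, and call the
remaining measure $\mu'$. At most $2n^{-2}$ of the mass is lost. Put
$\hat\mu'(\rho)=\sum_\omega\mu'(\omega)\rho(\omega)$.

Let $\rho$ be an irreducible unitary representation of dimension $D>1$. Each
irreducible constituent of its restriction to $H_1\times\dots\times H_8$ is a
tensor product of eight factors, one of which has dimension at most $D^{1/8}$.
So the space is an orthogonal sum $V_1\oplus\dots\oplus V_8$, where $V_i$ is
$H_i$-invariant and all its irreducible $H_i$-constituents have dimension at
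most $D^{1/8}$.

Fix $v\in V_i$, and let $\Pi$ be the orthogonal projection onto the span of
$\rho(H_i)v$. This span is a quotient of the regular representation of $H_i$, so
an irreducible of dimension $k$ occurs in it at most $k$ times. Since
$k^2\le D^{3/8}k^{-1}$ for $k\le D^{1/8}$, the rank of $\Pi$ is at most
$ZD^{3/8}$, where $Z<\infty$ is the supremum over $n$ of the sum \eqref{zeta}
with $s=1$. For a unit vector $u$ we have
$|\langle u,\rho(\omega)v\rangle|\le|\Pi\rho(\omega)^{-1}u|\,|v|$, and the right
side is constant on each coset $\omega H_i$. By Cauchy--Schwarz and Schur
orthogonality,
\[
|\langle u,\hat\mu'(\rho)v\rangle|
\le\frac{2|v|}{n!}\sum_\omega|\Pi\rho(\omega)^{-1}u|
\le2|v|\Bigl(\frac{\operatorname{rank}\Pi}{D}\Bigr)^{1/2}.
\]
Adding over the eight subspaces shows that $\hat\mu'(\rho)$ has operator norm at
most $(32Z)^{1/2}D^{-5/16}$. Also $|\hat\mu'(\sgn)|\le3n^{-2}$. Fourier
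inversion and \eqref{zeta} now give, for every $\omega$,
\[
n!\,(\mu')^{*10}(\omega)\ge(1-2n^{-2})^{10}-(3n^{-2})^{10}
-(32Z)^5\sum_{\dim\rho>1}(\dim\rho)^{2-50/16}=1-O(n^{-9/8}).
\]
Since $\mu\ge\mu'$, the lemma follows.
\end{proof}

Suppose that $S_n$ acts orthogonally on a Euclidean space, and let
$\sigma,\sigma'$ be i.i.d.\ random permutations. The variance of $\sigma\cdot v$
is
\begin{equation}\label{dir}
\cE(v)=\|v\|^2-\|\E\,\sigma\cdot v\|^2
=\tfrac12\E\|\sigma\cdot v-\sigma'\cdot v\|^2=\langle v,(I-K)v\rangle,
\qquad Kv=\E[\sigma^{-1}\sigma'\cdot v].
\end{equation}
If a map $\Phi$ between two such spaces, not necessarily linear, commutes with
the actions and is $\ell$-Lipschitz, then \eqref{dir} gives
\begin{equation}\label{lip}
\cE(\Phi(v))\le\ell^2\cE(v).
\end{equation}
One of the maps we use is covered by the following inequality of Araki and
Yamagami \cite{AY}.

\begin{lemma}\label{ay}
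Real matrices $X,Y$ of the same shape satisfy
$|(XX\tp)^{1/2}-(YY\tp)^{1/2}|\le\sqrt2\,|X-Y|$.
\end{lemma}

\begin{proof}
If $S,S'$ are symmetric, with eigenvalues $a_i,b_j$ and orthonormal eigenvectors
$u_i,v_j$, then $|S-S'|^2=\sum_{i,j}(a_i-b_j)^2\langle u_i,v_j\rangle^2$. This
does not increase when the eigenvalues are replaced by their absolute values.
Apply this to $\left(\begin{smallmatrix}0&X\\X\tp&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&Y\\Y\tp&0\end{smallmatrix}\right)$, and keep the
upper left block.
\end{proof}

When $S_n$ acts on the functions on a finite set by permuting its points, $K$ is
a symmetric stochastic matrix. We can then use the standard ground state
inequality.

\begin{lemma}\label{ground}
If $K$ is a symmetric stochastic matrix and $\Psi>0$, then
\[
\langle v,(I-K)v\rangle\ge\sum_av(a)^2\,\frac{(I-K)\Psi(a)}{\Psi(a)}.
\]
\end{lemma}

\begin{proof}
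Multiply $2v(a)v(b)\le v(a)^2\Psi(b)/\Psi(a)+v(b)^2\Psi(a)/\Psi(b)$ by $K(a,b)$
and sum.
\end{proof}

Lastly, fix $p\in(0,1)$ and consider functions of a $p$-random set $F$, with the
$L^2$ norm $\|\cdot\|$. Let $E_y$ denote averaging over whether $y\in F$, and
put $N_y=I-E_y$ and $N=\sum_yN_y$. The operator $e^{-sN}$ resamples each
coordinate independently with probability $1-e^{-s}$. The functions
\[
\chi_S(F)=\prod_{y\in S}\frac{\one_{y\in F}-p}{\sqrt{p(1-p)}},\qquad S\subset[n],
\]
form an orthonormal basis, and $N_y\chi_S=\one_{y\in S}\chi_S$.

\begin{lemma}\label{smooth}
Let $h_1,\dots,h_n$ be functions of $F$ with $0\le h_x\le n^{18}$ and
$\sum_x\E h_x=1$. There is an $s\in(0,1/4)$ for which the functions
$u_x=(e^{-sN}h_x)^{1/2}$ satisfy $\sum_x\langle u_x,Nu_x\rangle\le19\log n$.
\end{lemma}

\begin{proof}
Discard any $h_x$ that vanishes identically, and let
$H(s)=\sum_x\E[u_x^2\log u_x^2]$. Then $H(0)\le18\log n$. By Jensen's
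inequality, $H(1/4)\ge\sum_x\E h_x\log\E h_x\ge-\log n$. So
$-H'(s)\le76\log n$ for some $s\in(0,1/4)$. On the other hand, the inequality
$(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$ gives
\[
-H'(s)=\sum_x\langle\log u_x^2,Nu_x^2\rangle\ge4\sum_x\langle u_x,Nu_x\rangle.
\qedhere
\]
\end{proof}

\section{General set-up: collisions and hidden cards}\label{secgen}

\subsection{Collisions}

A \emph{matching} $M$ is a set, possibly empty, of disjoint pairs of positions.
Let $c(M)$ be the permutation obtained by tossing a fair coin for each pair of
$M$ and transposing the pairs whose coins show heads. The two cards of each pair
are said to \emph{collide}. A \emph{Monte shuffle} is a random permutation
\[
\pi=\nu\,c(M),
\]
where the permutation $\nu$ and the matching $M$ have an arbitrary joint law and
are independent of the coins. In \cite{M09} the collisions come after $\nu$.
This gives the same class, because $c(M)\nu=\nu\,c(\nu^{-1}M)$. Let
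$\pi_s=\nu_sc(M_s)$ be independent copies of $\pi$, and let
$\pi_{(t)}=\pi_t\cdots\pi_1$. Define
\[
W(x,y)=\P(\{x,y\}\in M),\qquad\kappa=\min_x\sum_yW(x,y).
\]
The group $S_n$ acts on functions $\phi$ of an ordered pair of distinct
positions by $(\sigma\cdot\phi)(\sigma x,\sigma y)=\phi(x,y)$. The
\emph{two-card relaxation time} is
\[
\tau=\min\Bigl\{t\ge1:\ \|\E\,\pi_{(t)}\cdot\phi\|_2\le\tfrac12\|\phi\|_2
\ \text{ whenever }\sum_{x\ne y}\phi(x,y)=0\Bigr\}.
\]
If $T_2$ is the mixing time of the two-card chain, then $\tau\le3T_2$. Indeed,
the $3T_2$-step transition matrix minus its limit has absolute row sums at most
$1/8$ and absolute column sums at most $2$, so its operator norm is at most
$1/2$.

\subsection{Hidden cards}

Fix $F\subset[n]$ and call the cards of $F$ \emph{hidden}. At time $s$ they
occupy the set $F_s=\pi_{(s)}F$. Let $\cG_t$ be the $\sigma$-field generated by
$(\nu_s,M_s)$ for $s\le t$, together with the coins of all collisions up to time
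$t$ except those between two hidden cards. It determines the sets $F_s$, and the
paths of the cards outside $F$, up to time $t$. The remaining coins do not
affect the sets $F_s$, so given $\cG_t$ they are still fair and independent.

Let $A_{M,F}$ be the orthogonal projection that replaces the entries $f(x),f(y)$
of a vector by their average, for each pair $\{x,y\}\in M$ contained in $F$.
Averaging over the remaining coins gives
\begin{equation}\label{B}
B_t:=\E[U_{\pi_{(t)}}\mid\cG_t]
=U_{\pi_t}A_{M_t,F_{t-1}}\cdots U_{\pi_1}A_{M_1,F}.
\end{equation}
Note that for every vector $f$,
\begin{equation}\label{loss}
|f|^2-\E|A_{M,F}f|^2=\tfrac14\sum_{x,y\in F}W(x,y)(f(x)-f(y))^2.
\end{equation}

Let $V_F$ be the space of vectors that are supported on $F$ and sum to zero, and
let $\Pi_F$ be the orthogonal projection onto $V_F$. The matrix $B_t$ is a
contraction that maps $V_F$ into $V_{F_t}$ and $\one_F$ to $\one_{F_t}$. So for
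$x\in F$, the vector $B_t\Pi_F\delta_x$ is the conditional law of the position
of card $x$ minus the uniform law on $F_t$. Now let $F$ be $p$-random and
independent of the shuffles, and define the \emph{energy}
\[
e_t(p)=\E|B_t\Pi_F|^2 .
\]
We always have $|B_t\Pi_F|^2\le n$, and each $F_s$ is again $p$-random. The next
proposition follows the scheme of \cite{OA1}.

\begin{proposition}\label{reduce}
If $e_t(p)\le n^{-8}$ for all $p\in[1/8,1)$, then $T_*\le10t$.
\end{proposition}

\begin{proof}
We check the hypotheses of Lemma~\ref{blocks} for $\sigma=\pi_{(t)}$. Given
$(\nu_s,M_s)_{s\le t}$, the sign of $\sigma$ is uniform unless all the $M_s$ are
empty. In that case $B_t$ is a permutation matrix and
$|B_t\Pi_F|^2\ge|F|-1$. Hence $|\E\sgn\sigma|\le e_t(1/2)/(n/2-1)\le n^{-2}$.

Give the cards i.i.d.\ labels $\ell_x$, uniform on $(0,1)$, and let
$F^i=\{x:(i-1)/8<\ell_x\le i/8\}$. Fix the labels for the moment, and put
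$F(x)=\{y:\ell_y\le\ell_x\}$. Reveal the positions of the cards outside $F^1$ in
decreasing order of label. Replacing the successive conditional laws by uniform
ones, one at a time starting from the last, gives
\[
d(F^1)\le\sum_{x:\,\ell_x>1/8}
\E\bigl\|\mathrm{Law}\bigl(\sigma(x)\mid\sigma(y),\,y\notin F(x)\bigr)
-\mathrm{Unif}(\sigma F(x))\bigr\|_{\rm TV}.
\]
By convexity, the term for $x$ does not decrease if we condition on all of
$\cG_t$, with hidden set $F(x)$. By Cauchy--Schwarz it is then at most
$\frac12(n\,\E|B_t\Pi_{F(x)}\delta_x|^2)^{1/2}$.

Now average over the labels. Given $\ell_x=p$, the set $F(x)$ is a $p$-random
set conditioned to contain $x$. So the conditional mean of
$|B_t\Pi_{F(x)}\delta_x|^2$ is at most $e_t(p)/p\le8n^{-8}$. It follows that
$\E\,d(F^1)\le\sqrt2\,n^{-5/2}$. The sets $F^i$ all have the same law, so
$\sum_id(F^i)\le8\sqrt2\,n^{-5/2}\le n^{-2}$ for some choice of labels.
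\end{proof}

\subsection{Warm-up: Morris's hypothesis}\label{warm}

Fix $t$, and let $T$ be a random time in $\{0,\dots,t\}$ that is independent of
the shuffles. As in \cite{M09}, two cards are \emph{matched} if they collide
with each other in one of the steps $T+1,\dots,t$ and, for both of them, this is
the first collision after time $T$. Morris's hypothesis with all
$\alpha_i\ge\alpha$ implies that of the next theorem.

\begin{theorem}\label{warmthm}
If every two cards are matched with probability at least $\alpha/n$, then
$T_*=O(t\alpha^{-1}\log n)$.
\end{theorem}

\begin{proof}
We start as in \cite{M09}. Let $M^*$ be the set of matched pairs. From time $T$
until its next collision, a card is moved only by the $\nu_s$. So $M^*$, and the
collisions at which its pairs meet, do not depend on the coins tossed after time
$T$. Reversing the coin at which a matched pair $\{x,y\}$ meets replaces
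$\pi_{(t)}$ by $\pi_{(t)}(x\ y)$. Thus $\pi_{(t)}$ has the same law as
$\pi_{(t)}c(M^*)$, with fresh coins. This is a Monte shuffle with
$W(x,y)\ge\alpha/n$ for $x\neq y$, and we work with it from now on.

For $f\in V_F$, the right side of \eqref{loss} is at least
$\alpha|F|\,|f|^2/(2n)$. By \eqref{B} and Hoeffding's inequality, for $p\ge1/8$,
\[
e_k(p)\le n\,\E\Bigl(1-\frac{\alpha|F|}{2n}\Bigr)^k
\le ne^{-\alpha k/32}+ne^{-n/128}.
\]
Take $k=\lceil320\alpha^{-1}\log n\rceil$ and apply Proposition~\ref{reduce}.
\end{proof}

The bound is attained when each step is a collision of a uniformly random pair.
There $t=1$ and $\alpha=2/(n-1)$, and order $n\log n$ steps are needed to touch
all the cards.

\section{Main Theorem}\label{secmain}

\begin{theorem}\label{main}
There are universal constants $C$ and $n_0$ such that every Monte shuffle on
$n\ge n_0$ cards satisfies
\[
\Tmix\le T_*\le C\Bigl(\tau+\frac1\kappa\Bigr)\log n .
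\]
\end{theorem}

In the warm-up every two hidden cards had a chance to collide. In general a card
has few possible partners, and the energy can fail to decrease for two reasons.
The two entries being averaged may already be equal, or the partner may not be
hidden. Lemmas~\ref{orth} and~\ref{partner} use the two-card chain to exclude
these possibilities.

Assume $\tau<\infty$ and $\kappa>0$. Fix $p\in[1/8,1)$, and let $F$ be
$p$-random and independent of the shuffles. Let $\cH$ be the space of maps $g$
from subsets of $[n]$ to real $n\times n$ matrices such that
$g(F)=\Pi_Fg(F)\Pi_F$, with the norm $\|g\|^2=\E|g(F)|^2$. We write $g_x(F)$ for
row $x$ of $g(F)$. This row vanishes if $x\notin F$. The formulas
\[
(\sigma\cdot g)(\sigma F)=U_\sigma g(F)U_\sigma\tp,\qquad
(\cB_tg)(F_t)=B_tg(F)B_t\tp
\]
define an orthogonal action of $S_n$ on $\cH$ and a random linear contraction
$\cB_t$ of $\cH$. In the second formula $B_t$ is the matrix \eqref{B} for the
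hidden set $F$. By \eqref{B}, $\cB_t$ is a product of $t$ independent copies of
$\cB_1$. Hence $\E\cB_t=Q^t$, where $Q=\E\cB_1$. Put
\[
\eta_t(g)=\|g\|^2-\|Q^tg\|^2 .
\]
For any action of $S_n$, we write $\cE_t$ for the form \eqref{dir} with
$\sigma=\pi_{(t)}$.

\begin{lemma}\label{small}
For $g\in\cH$ and $t\ge1$ we have $\cE_t(g)\le5\eta_t(g)$, and
\begin{equation}\label{rows}
\sum_{x,y}W(x,y)\,\E\bigl[\one_{x,y\in F}\,|g_x-g_y|^2\bigr]\le4\eta_1(g).
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta_t(g)=a+b$, where
\[
a=\|g\|^2-\E\|\cB_tg\|^2,\qquad b=\E\|\cB_tg-Q^tg\|^2 .
\]
Abbreviate $U=U_{\pi_{(t)}}$, $B=B_t$ and $g=g(F)$. Since $U$ is orthogonal and
$B$ is its conditional expectation,
\begin{equation}\label{pyth}
\E|(U-B)g|^2=\E|g|^2-\E|Bg|^2\le\E|g|^2-\E|BgB\tp|^2=a .
\end{equation}
The same bound holds for $g\tp$. Now
$UgU\tp-BgB\tp=(U-B)gU\tp+Bg(U-B)\tp$, so
$\E\|\pi_{(t)}\cdot g-\cB_tg\|^2\le4a$. A variance is at most the mean square
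distance to any fixed point, so
\[
\cE_t(g)\le\E\|\pi_{(t)}\cdot g-Q^tg\|^2\le(2\sqrt a+\sqrt b)^2\le5(a+b).
\]
For \eqref{rows}, take $t=1$ in \eqref{pyth} and apply \eqref{loss} to each
column of $g(F)$.
\end{proof}

In the next two lemmas $g\in\cH$ satisfies
\begin{equation}\label{stand}
\|g\|=1,\qquad|g(F)|^2\le n^{18}\ \text{ for all }F,\qquad
\eps:=\eta_\tau(g)+\eta_1(g)/\kappa\le1 .
\end{equation}
Let $w(x,y)=W(x,y)/\sum_zW(x,z)$. Then $w$ is a stochastic matrix with zero
diagonal, and $\kappa w\le W$.

The first lemma says that the rows belonging to colliding cards are nearly
orthogonal. Taking the square root of a Gram matrix, as we do in its proof, is
a familiar way of producing almost invariant vectors; see for example \cite{Be}.

\begin{lemma}\label{orth}
Under \eqref{stand}, $\ \sum_{x,y}w(x,y)\,\E\langle g_x,g_y\rangle\le28\sqrt\eps$.
\end{lemma}

\begin{proof}
Let $\Gamma=\E[g(F)g(F)\tp]$, so that $\Gamma(x,y)=\E\langle g_x,g_y\rangle$,
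and let $R=\Gamma^{1/2}$. Then $|R|=1$. The columns of $g(F)$ sum to zero, so
$R\one=0$.

Let $S_n$ act on matrices by conjugation. The map $g\mapsto R$ commutes with the
actions. It is $\sqrt2$-Lipschitz by Lemma~\ref{ay}, applied to the matrix
formed by placing the blocks $\P(F)^{1/2}g(F)$ side by side. By \eqref{lip} and
Lemma~\ref{small}, $\cE_\tau(R)\le10\eps$.

Let $\bar R$ be the average of $U_\sigma RU_\sigma\tp$ over $S_n$, and put
$R^0=R-\bar R$. Since $\bar R\one=0$, we have $\bar R=a\Pi_{[n]}$, where
$a\ge0$ and $a^2(n-1)\le1$. The off-diagonal part of $R^0$ is a function of two
positions with sum zero. Its diagonal is a function of one position with sum
zero, which may be regarded as a function of two. The definition of $\tau$
applies to both parts and gives $\cE_\tau(R)=\cE_\tau(R^0)\ge\frac34|R^0|^2$.
Therefore
\begin{equation}\label{R0}
|R^0|\le4\sqrt\eps .
\end{equation}

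Next let $r(x)=(\E|g_x|^2)^{1/2}$. This is the norm of row $x$ of $R$, and
$|r|=1$. The map $g\mapsto r$ commutes with the actions and is $1$-Lipschitz, so
$\cE_1(r)\le5\kappa\eps$. Since $\E U_\pi r=\E U_\nu A_{M,[n]}r$, Jensen's
inequality and \eqref{loss} give
\[
\cE_1(r)\ge|r|^2-\E|A_{M,[n]}r|^2\ge\frac\kappa4\sum_{x,y}w(x,y)(r(x)-r(y))^2 .
\]
As $\sum_{x,y}w(x,y)r(x)^2=1$, the triangle inequality yields
\begin{equation}\label{ry}
\Bigl(\sum_{x,y}w(x,y)r(y)^2\Bigr)^{1/2}\le1+\sqrt{20\eps}\le1+\sqrt{20}.
\end{equation}

Finally, $\Gamma=R^2=aR+R^0R$. Let $R^0_x$ be row $x$ of $R^0$. For $x\ne y$ we
have $R(x,y)=R^0(x,y)-a/n\le|R^0_x|$, and hence
$\Gamma(x,y)\le|R^0_x|\,(a+r(y))$. By Cauchy--Schwarz, \eqref{R0} and
\eqref{ry},
\[
\sum_{x,y}w(x,y)\Gamma(x,y)\le|R^0|\bigl(a\sqrt n+1+\sqrt{20}\bigr)\le28\sqrt\eps .
\qedhere
\]
\end{proof}

The second lemma says that the partner of $x$ is often hidden, even when $F$ is
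weighted by $|g_x(F)|^2$. The idea of deducing a spectral bound for a random set
from one for single points, by looking at Fourier supports, appears in the work
of Kechris and Tsankov \cite{KT} on Bernoulli shifts. On a finite set we must
first smooth, in order to make those supports small.

\begin{lemma}\label{partner}
Under \eqref{stand},
$\ \sum_{x,y}w(x,y)\,\E\bigl[\one_{y\in F}\,|g_x|^2\bigr]\ge\frac1{64}-15\eps$.
\end{lemma}

\begin{proof}
Let $h_x=|g_x|^2$, and take $s$ and $u_x=(e^{-sN}h_x)^{1/2}$ from
Lemma~\ref{smooth}. Expand $u_x=\sum_Sv(x,S)\chi_S$. Then
\begin{equation}\label{degree}
\sum_{x,S}v(x,S)^2|S|\le19\log n .
\end{equation}
Keep $s$ fixed and regard $v$ as a function of $g$. This map commutes with the
actions, where $S_n$ acts on $v$ by permuting the pairs $(x,S)$. It is also
$1$-Lipschitz. Indeed, $u_x(F)$ is the $L^2$ norm of $g_x$ under the probability
measure $e^{-sN}(F,\cdot)$, so if $\tilde u$ comes from $\tilde g$ then
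$(u_x-\tilde u_x)^2\le e^{-sN}|g_x-\tilde g_x|^2$. Taking expectations and using
Parseval's identity gives $\|v-\tilde v\|_2\le\|g-\tilde g\|$. Hence
\begin{equation}\label{Ev}
\cE_\tau(v)\le5\eps .
\end{equation}

We now build a function $\Psi$ to use in Lemma~\ref{ground}. Let $K$ be the
operator in \eqref{dir} for $\sigma=\pi_{(\tau)}$. On functions of two distinct
positions with sum zero, $K$ has norm at most $1/4$. As a function of two
distinct positions, $w$ has mean $1/(n-1)$ and $\ell^2$ norm at most $\sqrt n$.
So for $k=\lceil\frac34\log_2n\rceil$ we have, pointwise,
\[
K^kw\le\frac1{n-1}+4^{-k}\sqrt n\le\frac3n,
\qquad\text{and hence}\qquad2^kK^kw\le6n^{-1/4}.
\]
The function $G=\sum_{j=0}^{k-1}2^jK^jw$ is nonnegative and satisfies
\[
(I-K)G=\tfrac12\bigl(G+w-2^kK^kw\bigr)\ge\tfrac12\bigl(G+w-6n^{-1/4}\bigr).
\]
Put
\[
\Psi(x,S)=1+\sum_{y\in S\setminus\{x\}}G(x,y),\qquad
w(x,S)=\sum_{y\in S}w(x,y).
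\]
A permutation carries the pairs $(x,y)$ with $y\in S\setminus\{x\}$ to the
corresponding pairs for the image of $(x,S)$. So $K$ acts on $\Psi$ term by
term, and
\[
(I-K)\Psi(x,S)\ge\tfrac12\bigl(\Psi(x,S)-1+w(x,S)-6n^{-1/4}|S|\bigr).
\]
Since $\Psi\ge1$ and $w(x,S)\le1$, it follows that
\[
\frac{(I-K)\Psi(x,S)}{\Psi(x,S)}\ge\tfrac12\bigl(w(x,S)-6n^{-1/4}|S|\bigr).
\]
Lemma~\ref{ground}, together with \eqref{degree} and \eqref{Ev}, now gives
\begin{equation}\label{infl}
\sum_{x,y}w(x,y)\|N_yu_x\|^2=\sum_{x,S}v(x,S)^2w(x,S)
\le10\eps+114\,n^{-1/4}\log n .
\end{equation}

Thus $u_x$ depends little on whether the partner of $x$ is hidden. To use this,
note that $E_yu_x=u_x-N_yu_x$ is independent of $\one_{y\in F}$. Therefore
\[
p\bigl(\|u_x\|^2-\|N_yu_x\|^2\bigr)=\|\one_{y\in F}E_yu_x\|^2
\le2\,\E[\one_{y\in F}u_x^2]+2\|N_yu_x\|^2 .
\]
Also $\|u_x\|^2=\E h_x$. Since $e^{-sN}$ is self-adjoint and
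$e^{-sN}\one_{y\in F}\le\one_{y\in F}+sp$, we have
\[
\E[\one_{y\in F}u_x^2]\le\E[\one_{y\in F}h_x]+\frac p4\,\E h_x .
\]
Combining the last two displays,
\[
\E[\one_{y\in F}h_x]\ge\frac p4\,\E h_x-\frac32\|N_yu_x\|^2 .
\]
Multiply by $w(x,y)$ and sum. By \eqref{infl} the result is at least
$\frac1{32}-15\eps-171n^{-1/4}\log n$, which proves the lemma for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $g$ satisfies \eqref{stand}. Rows indexed outside $F$ vanish, so
\[
\one_{x,y\in F}\,|g_x-g_y|^2\ge\one_{y\in F}\,|g_x|^2-2\langle g_x,g_y\rangle .
\]
By \eqref{rows} and Lemmas~\ref{orth} and~\ref{partner},
$4\eps\ge\frac1{64}-15\eps-56\sqrt\eps$. This forces $\eps\ge c:=4800^{-2}$. By
homogeneity, we have shown that
\begin{equation}\label{key}
\eta_\tau(g)+\eta_1(g)/\kappa\ge c\|g\|^2
\qquad\text{whenever }\max_F|g(F)|^2\le n^{18}\|g\|^2 .
\end{equation}

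Let $g^0(F)=\Pi_F$, and put $g^t=Q^tg^0$ and $a_t=\|g^t\|^2$. The sequence $a_t$
is nonincreasing. Each $g^t(F)$ is an average of matrices of the form
$B_t\Pi_{F'}B_t\tp$, so $|g^t(F)|^2\le n$. Moreover,
\begin{equation}\label{trace}
e_t(p)=\E\tr(B_t\Pi_FB_t\tp)=\E\tr g^t(F)\le\sqrt{na_t}.
\end{equation}
Let $m=\lceil1/\kappa\rceil$. Whenever $a_s\ge n^{-17}$ we may apply \eqref{key}
to $g^s$, and we obtain
\[
ca_s\le(a_s-a_{s+\tau})+m(a_s-a_{s+1}).
\]
If $a_{t+m+\tau}\ge n^{-17}$, then summing over $t\le s<t+m$ gives
$cm\,a_{t+m+\tau}\le2m(a_t-a_{t+m+\tau})$. That is,
$a_{t+m+\tau}\le a_t/(1+c/2)$. Since $a_0\le n$, there is a
$t=O((m+\tau)\log n)$, not depending on $p$, for which $a_t\le n^{-17}$. Then
$e_t(p)\le n^{-8}$ by \eqref{trace}, and Proposition~\ref{reduce} completes the
proof.
\end{proof}

\begin{remarks}
(1) Suppose that $\pi$ and $\pi^{-1}$ have the same law. Let $\theta$ be the
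largest absolute value of an eigenvalue of the chain on $S_n$, restricted to
functions of mean zero. The definition of $T_*$ gives $\theta^{T_*}\le1/n$. Thus
the relaxation time of the whole deck, which is at least $\tau$, is at most
$\lceil T_*/\log_2n\rceil$. Hence
\[
(\tau-1)\log_2n\le T_*\le C(\tau+1/\kappa)\log n .
\]
So the term $\tau\log n$ is sharp for every such shuffle with $\tau\ge2$. It
also follows that the relaxation time of the whole deck is $O(\tau+1/\kappa)$.

(2) The second term is needed as well. Let $n$ be prime and
$\log n\le k\le n/2$. Apply a uniformly random affine bijection of $\Z_n$, and
then collide $k$ fixed disjoint pairs of positions. Here $\tau=1$ and
$\kappa=2k/n$. One step takes at most $n^22^k$ values, so $\Tmix$ is at least of
order $\kappa^{-1}\log n$.

(3) One card would not suffice. A uniformly random permutation preserving a
fixed perfect matching is a Monte shuffle with $\kappa=1$. It mixes each card in
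one step and never mixes the deck.
\end{remarks}

\section{Thorp shuffle}

Let $n$ be even, label the positions by $\Z_n$, and write $x'=x+n/2$. The Thorp
shuffle is the Monte shuffle in which $M$ consists of all the pairs $\{x,x'\}$,
and $\nu(x)=2x$, $\nu(x')=2x+1$ for $0\le x<n/2$.

\begin{theorem}\label{thorp}
For all large even $n$, the Thorp shuffle satisfies
\[
2\log_2n-O(1)\le\Tmix\le T_*\le6500\log n .
\]
\end{theorem}

For this shuffle $\tau$ grows with $n$, so we bound the energy directly. The
recursion below is modeled on the one that \cite{OA1} derives for the hypercube.
That argument uses two facts special to powers of $2$: a sweep through the
coordinates annihilates every vector of sum zero, and the two halves of the cube
evolve independently. We replace them by \eqref{arc} and by the disjointness of
two sets of ancestors.

\begin{proof}
The lower bound is the usual count: $t$ shuffles produce at most $2^{tn/2}$
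permutations.

Let $P=\E U_\pi$. Then $P\delta_y=\frac12(\delta_{2y}+\delta_{2y+1})$, and so
$P^j\delta_y=2^{-j}\sum_{0\le i<2^j}\delta_{2^jy+i}$. This is a constant vector,
not depending on $y$, plus $2^{-j}$ times the indicator of an arc of at most
$2^j$ positions. Therefore
\begin{equation}\label{arc}
|P^j(\delta_y-\delta_z)|^2\le2^{1-j}\qquad\text{for all }y,z\text{ and }j\ge0 .
\end{equation}

Fix $p\in[1/8,1)$ and write $e_t=e_t(p)$. Let $Y_t=B_t\Pi_F$. Its row $Y_t(x)$
vanishes for $x\notin F_t$. By \eqref{B},
\[
Y_{t+1}=PY_t+\sum_{\substack{0\le x<n/2\\ \{x,x'\}\not\subset F_t}}
\pm\tfrac12(\delta_{2x}-\delta_{2x+1})\bigl(Y_t(x)-Y_t(x')\bigr),
\]
where the signs are the coins of step $t+1$. In each term of the sum at most one
of the two rows is nonzero. Put
\[
b_t=\E\sum_{x\in\Z_n}|Y_t(x)|^2\,\one_{x'\notin F_t}.
\]
Iterate the recursion for $Y_t$. The signs are fair and independent given the
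past, so all cross terms have mean zero. Each nonzero column of $\Pi_F$ is an
average of vectors $\delta_y-\delta_z$, so \eqref{arc} also bounds
$|P^t\Pi_F|^2$. We obtain
\begin{equation}\label{renew}
e_t\le n2^{1-t}+\sum_{s=0}^{t-1}2^{s-t}b_s .
\end{equation}

Next we bound $b_s$. Let $k=\lfloor\log_2n\rfloor-1$, so that
$n/4<2^k\le n/2$. For $1\le j\le k$, let $I_j(x)$ be the set of positions from
which a card can reach $x$ in $j$ steps. This set is a union of pairs of $M$.
The matrix $P^j$ is doubly stochastic with entries $0$ and $2^{-j}$, so
$|I_j(x)|=2^j$. The positions that can be reached from a given one in $j$ steps
form an arc of at most $n/2$ points, which cannot contain both $x$ and $x'$.
Hence
\[
I_j(x)\cap I_j(x')=\emptyset\qquad(1\le j\le k).
\]

Let $s\ge k$, and condition on $F$ and on the first $s-k$ steps. By induction,
$Y_s(x)$ and $\one_{x\in F_s}$ are then determined by the coins of step $s-j+1$
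for the pairs contained in $I_j(x)$, where $1\le j\le k$. These coins are
distinct from the ones that serve for $x'$. So $Y_s(x)$ and $\one_{x'\in F_s}$
are conditionally independent. The conditional probability that $x'\in F_s$ is
$2^{-k}|F_{s-k}\cap I_k(x')|$. Since $F_{s-k}$ is $p$-random, Hoeffding's
inequality shows that this is at least $1/16$ for every $x$, except on an event
of probability at most $ne^{-n/512}$. On that event we use $|Y_s|^2\le n$. Thus
\begin{equation}\label{bs}
b_s\le\tfrac{15}{16}e_s+\beta\quad(s\ge k),\qquad\text{where }\beta=n^2e^{-n/512}.
\end{equation}

Let $q=63/64$. We claim that $e_t\le62nq^{t-k}+16\beta$ for all $t$. For
$t\le k$ this holds because $e_t\le n$. For $t>k$, use $b_s\le n$ when $s<k$,
and use \eqref{bs} and induction when $s\ge k$. Since
$\sum_{j\ge1}(2q)^{-j}=32/31$, inequality \eqref{renew} gives
\[
e_t\le2n2^{k-t}+\frac{15}{16}\cdot\frac{32}{31}\cdot62nq^{t-k}+16\beta
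\le62nq^{t-k}+16\beta ,
\]
as claimed. For $t=k+\lceil640\log n\rceil$ we get
$e_t\le62n^{-9}+16\beta\le n^{-8}$. By Proposition~\ref{reduce},
$T_*\le10t\le6500\log n$.
\end{proof}

\section{$L$-reversal chain}

Let $1\le L\le n-1$, and label the positions by $\Z_n$. In a step of the
$L$-reversal chain, $v\in\Z_n$ and $l\in\{0,\dots,L\}$ are chosen uniformly and
independently, and the order of the cards in positions $v,\dots,v+l$ is
reversed.

\begin{theorem}\label{lrev}
The $L$-reversal chain satisfies
$\Tmix\le T_*=O\bigl((n\vee n^3/L^3)\log n\bigr)$, uniformly in $L$.
\end{theorem}

\begin{proof}
We put the chain in Monte form as in \cite{M09}. Let $\mu_l$ be the law of a
step given $l$, and let $\mu_{-1}=\mu_0$, the point mass at the identity. For
$l\ge1$, choose $v$ uniformly, collide the cards at $v$ and $v+l$, and reverse
the cards strictly between them. This move has law
$\frac12(\mu_l+\mu_{l-2})$. The identity
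\[
\sum_{l=0}^L\mu_l=\sum_{l=1}^L\tfrac12(\mu_l+\mu_{l-2})+\tfrac12\mu_{L-1}+\tfrac12\mu_L
\]
shows that the chain is a Monte shuffle with
$\kappa=\frac L{L+1}\cdot\frac2n\ge\frac1n$.

By \cite[Theorem 1.1]{CCM}, the chain on $S_n$ with $l$ uniform on
$\{1,\dots,L\}$ has spectral gap at least $c/(n\vee n^3/L^3)$, for a universal
$c>0$. Allowing $l=0$ multiplies the gap by $L/(L+1)\ge1/2$, and it makes every
eigenvalue at least $-1+2/(L+1)\ge-1+2/n$. The two-card chain is symmetric and
is a projection of the chain on $S_n$, so its eigenvalues obey the same bounds.
Hence $\tau=O(n\vee n^3/L^3)$, and Theorem~\ref{main} applies.
\end{proof}

The continuous-time chain of \cite{D,CCM} is this chain run at the times of a
Poisson process of rate $(L+1)/L$, so the same bound holds for it. Together with
Durrett's lower bound \cite{D}, this shows that its mixing time is
$\Theta((n\vee n^3/L^3)\log n)$.

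\section{Interchange process}

Let $(c_{xy})$ be the edge weights of a connected graph on $[n]$. In the
interchange process the cards at $x$ and $y$ are exchanged at rate $c_{xy}$. Let
$\lambda$ be the spectral gap of the random walk performed by one card. Caputo,
Liggett and Richthammer \cite{CLR} proved that the process on $S_n$ also has
spectral gap $\lambda$.

\begin{theorem}\label{inter}
There is a universal constant $C$ such that, for every $n\ge2$ and every
connected weighted graph on $n$ vertices, the mixing time of the interchange
process is at most $C\lambda^{-1}\log n$.
\end{theorem}

\begin{proof}
For bounded $n$ this follows from the standard estimate
$\lambda^{-1}\log(4\,n!)$, so let $n$ be large. Put
$\Lambda=\sum_{\{x,y\}}c_{xy}$. Consider the Monte shuffle that collides a single
pair $\{x,y\}$, chosen with probability $c_{xy}/\Lambda$. Run at rate
$2\Lambda$, it is the interchange process.

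Testing the spectral gap on the indicator of $x$ gives
$\sum_yc_{xy}\ge(1-1/n)\lambda$. Hence $1\ge\kappa\ge\lambda/(2\Lambda)$. The
transition matrix of the shuffle is an average of orthogonal projections, so it
has no negative eigenvalues, and its gap is $\lambda/(2\Lambda)$. Hence
$\tau=O(\Lambda/\lambda)$. By Theorem~\ref{main},
$T_*\le m:=C'(\Lambda/\lambda)\log n$ for a universal $C'\ge1$. The number of
steps made by time $m/\Lambda=C'\lambda^{-1}\log n$ is Poisson with mean $2m$.
It is at least $m$ with probability $1-o(1)$, and the theorem follows.
\end{proof}

\end{document}
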